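\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\dot{H}^{1}}
\newcommand{\Hax}{\dot{H}^{1}_{\mathrm{ax}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Scattering for Energy-Critical ZK]{Scattering for the Energy-Critical Zakharov--Kuznetsov Equation with Axial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering in $\Hd(\R^{3})$ for axisymmetric solutions of the energy-critical generalized Zakharov--Kuznetsov equation. In the defocusing case the data are arbitrarily large. In the focusing case they fill the whole region below the ground state, and this threshold is optimal. On the threshold, a solution either scatters or approaches the ground state along a sequence of times.

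The proof rests on a monotonicity formula generated by dilations transverse to the direction of propagation. It replaces the comparison between the centers of mass and energy that is used for the generalized Korteweg--de Vries and Benjamin--Ono equations, and it keeps its sign up to the ground state.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the \emph{energy-critical generalized Zakharov--Kuznetsov equation}
\begin{equation}
\begin{cases}
\partial_{t}u+\partial_{x}(\Delta u+\mu u^{5})=0, & (t,x,y)\in\R\times\R\times\R^{2},\\
u(0)=u_{0}\in\Hd(\R^{3}),
\end{cases}\tag{ZK}\label{eq:ZK}
\end{equation}
where $u$ is real-valued and $\Delta=\partial_{x}^{2}+\Delta_{y}$. The equation is \emph{focusing} if $\mu=+1$ and \emph{defocusing} if $\mu=-1$. Its quadratic version models ion-acoustic waves in a magnetized plasma \cite{ZK}. Solutions that do not depend on $y$ solve the mass-critical generalized Korteweg--de Vries equation (gKdV).

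If $u$ solves \eqref{eq:ZK}, then so does $\lambda^{1/2}u(\lambda^{3}t,\lambda x,\lambda y)$. This scaling preserves the $\Hd$ norm and the conserved \emph{energy}
\[
E(u)\coloneqq\int_{\R^{3}}\frac{1}{2}|\nabla u|^{2}-\frac{\mu}{6}u^{6}.
\]
In the focusing case there is a static solution, the \emph{ground state}
\[
W(x,y)\coloneqq\Big(1+\frac{x^{2}+|y|^{2}}{3}\Big)^{-1/2},\qquad\Delta W+W^{5}=0.
\]
A function is \emph{axisymmetric} if it depends only on $x$ and $|y|$. Rotations about the $x$-axis are the only rotations that preserve \eqref{eq:ZK}, so this is the analogue of radial symmetry. We write $\Hax$ for the axisymmetric subspace of $\Hd$.

\medskip

The local theory in three dimensions was developed by Linares and Saut \cite{LS} and Ribaud and Vento \cite{RV} for the quadratic nonlinearity, and by Gr\"unrock \cite{Gr14} and Kinoshita \cite{Kin} for the cubic one. For higher powers, including \eqref{eq:ZK}, Gr\"unrock \cite{Gr15} obtained local well-posedness and small data global well-posedness at the critical regularity. We need a version of his theorem in Lebesgue spaces. Let $V(t)=e^{-t\partial_{x}\Delta}$, and for an interval $I$ put
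\[
\|u\|_{S_{I}}\coloneqq\|u\|_{L_{x}^{16/3}L_{y,t}^{16}(I)},\qquad\|u\|_{X_{I}}\coloneqq\|u\|_{S_{I}}+\|\nabla u\|_{L_{t,x,y}^{4}(I)}.
\]
A \emph{solution} on $I$ is a function that lies in $C_{J}\Hd\cap X_{J}$ for every compact $J\subseteq I$ and satisfies
\[
u(t)=V(t-t_{0})u(t_{0})-\mu\int_{t_{0}}^{t}V(t-s)\partial_{x}(u^{5})(s)\,ds,\qquad t,t_{0}\in I.
\]
It \emph{scatters forward in time} if it exists for all large $t$ and $V(-t)u(t)$ converges in $\Hd$ as $t\to+\infty$. Backward scattering is defined in the same way.

\begin{thm}[Critical local theory, cf.\ \cite{Gr15}]\label{thm:LWP}
Every $u_{0}\in\Hd$ generates a unique solution on a maximal interval $(T_{-},T_{+})$, and its energy is conserved. If $\|u\|_{S_{[0,T_{+})}}<\infty$, then $T_{+}=+\infty$ and $u$ scatters forward in time. The same holds for negative times. If $\|u_{0}\|_{\Hd}$ is small, then $u$ is global and $\|u\|_{X_{\R}}\lesssim\|u_{0}\|_{\Hd}$.
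\end{thm}

For large data, conservation of energy does not by itself give global existence, because the lifespan depends on the profile of $u_{0}$. Our main result settles the large data problem in the axisymmetric class, for both signs.

\begin{thm}[Global well-posedness and scattering]\label{thm:main}
Let $u_{0}\in\Hax$. If $\mu=+1$, assume in addition that
\[
E(u_{0})<E(W)\qquad\text{and}\qquad\|\nabla u_{0}\|_{L^{2}}<\|\nabla W\|_{L^{2}}.
\]
Then the solution of \eqref{eq:ZK} is global and scatters in both time directions. Moreover, $\|u\|_{S_{\R}}\leq L(E(u_{0}))$, where $L$ is a finite nondecreasing function on $[0,\infty)$ if $\mu=-1$, and on $[0,E(W))$ if $\mu=+1$.
\end{thm}

Since $W$ is axisymmetric and does not scatter, the threshold is optimal. The proof also shows that $W$ is the only obstruction on the threshold.

\begin{thm}[Threshold solutions]\label{thm:threshold}
Let $\mu=+1$, and let $u_{0}\in\Hax$ satisfy $E(u_{0})=E(W)$ and $\|\nabla u_{0}\|_{L^{2}}\leq\|\nabla W\|_{L^{2}}$. Then either the solution scatters forward in time, or there are $t_{n}\to T_{+}$, $\lambda_{n}>0$, $x_{n}\in\R$ and a sign such that
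\[
\lambda_{n}^{-1/2}u\big(t_{n},x_{n}+\lambda_{n}^{-1}x,\lambda_{n}^{-1}y\big)\to\pm W\quad\text{in }\Hd.
\]
The same holds for negative times.
\end{thm}

For the energy-critical nonlinear Schr\"odinger equation (NLS) with radial data, the counterpart of Theorem \ref{thm:main} is due to Bourgain \cite{Bou} in the defocusing case and to Kenig and Merle \cite{KM} in the focusing case. Threshold solutions were classified by Duyckaerts and Merle \cite{DM}. In three dimensions the radial assumption was removed in \cite{CKSTT} for the defocusing equation, and recently in \cite{SZ} for the focusing one.

For equations with unidirectional propagation, the large data theory grew out of Tao's observation \cite{Tao} that the center of energy of a defocusing gKdV solution outruns its center of mass. With this formula, Dodson \cite{Dod} proved scattering for the mass-critical gKdV. Farah, Linares, Pastor and Visciglia \cite{FLPV} treated higher powers. Kim and Kwon \cite{KK} proved scattering in the energy space for the generalized Benjamin--Ono equation (gBO), and Campos, Linares and Santos \cite{CLS} did so for the intermediate dispersions. All of these equations are defocusing and energy-subcritical. This leaves two questions for the class: whether scattering persists for the focusing sign up to the ground state, and whether it persists when the energy is scale invariant. No power of gKdV or gBO is energy-critical, and among the generalized Zakharov--Kuznetsov equations such a power first occurs in \eqref{eq:ZK}. Theorem \ref{thm:main} answers both questions there.

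Related results for Zakharov--Kuznetsov equations include global existence below the ground state in the plane \cite{FLP}, small data scattering at critical regularity in high dimensions \cite{HK}, the final state problem \cite{Seg}, and numerical studies of axisymmetric solutions \cite{KRS}. We know of no earlier large data global result for \eqref{eq:ZK}.

Two limitations should be stated. We do not treat data without symmetry; see Remark \ref{rem:symmetry}. Also, our monotonicity formula needs transverse variables, so it says nothing about the focusing gKdV and gBO on the line.

\subsection*{Outline of the Proof and Ideas}

We follow the compactness-contradiction scheme of \cite{KM}. Tao's formula is not available for the rigidity step. A wave packet with frequency $(\xi,\eta)$ moves along the axis with speed $3\xi^{2}+|\eta|^{2}$, while its energy per unit mass is proportional to $\xi^{2}+|\eta|^{2}$. Thus even in the linear flow the energy can lag behind the mass.

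We use instead the $L^{2}$-preserving dilations in $y$. They commute with $\partial_{x}$, so they preserve the symplectic form of \eqref{eq:ZK}, which dilations in $x$ do not. Their generator gives the formal identity
\begin{equation}
\frac{d}{dt}\,\frac{1}{2}\int(\partial_{x}^{-1}u)\,y\cdot\nabla_{y}u=K(u),\qquad K(u)\coloneqq\int|\nabla_{y}u|^{2}-\frac{2\mu}{3}u^{6}.\label{eq:formal}
\end{equation}
Identities of this kind go back to the blowup arguments of Turitsyn and Fal'kovich \cite{TF} and Saut \cite{Saut} for Kadomtsev--Petviashvili equations. A virial identity in a subset of the variables was used for NLS by Martel \cite{Mar}. Although $K$ contains only part of the kinetic energy, it is positive in the entire region below the ground state. We see this by stretching one variable in the Sobolev inequality, a device that also appears in \cite{CH}.

The functional in \eqref{eq:formal} is not defined on $\Hd$. We truncate the weight $y$, as in \cite{OT}, and we also truncate the operator $\partial_{x}^{-1}$. Since the problem is critical, both are cut at the same length $R$. The second truncation creates an error in which the average of $u^{5}$ along the axis is multiplied by a weight of size $R$. A scale invariant weighted inequality for axisymmetric functions (Lemma \ref{lem:weighted}) has exactly the strength needed to control it.

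For the compactness step, we run the local theory with Strichartz estimates in which $x$ plays the role of time. All exponents of $X_{I}$ are finite, so intervals can be subdivided and long-time perturbation holds in its usual form. In place of a full profile decomposition \cite{BG}, we extract one bubble at a time when the nonlinear solution concentrates, in the spirit of \cite{Bou}.

Finally, the monotonicity formula bounds the length of any time interval in terms of the largest spatial scale that the critical element takes on it. Over such a time the high frequency mass is almost conserved, as in \cite{CKSTT}, and this prevents the scale from shrinking. The two facts together rule out the critical element.

\subsection*{Notations}

We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and indicate parameters on which $C$ depends by subscripts. The norm of $L^{q}(\R^{3})$ is $\|\cdot\|_{q}$, the pairing of $L^{2}(\R^{3})$ is $\langle\cdot,\cdot\rangle$, and $\Hd=\{u\in L^{6}:\nabla u\in L^{2}\}$. The frequency variable is $k=(\xi,\eta)$, and the Fourier transform is unitary.

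Fix a smooth, radial, nonincreasing $\chi$ with $\chi=1$ for $|k|\leq1$ and $\chi=0$ for $|k|\geq2$. Let $P_{\leq\rho}$ have symbol $\chi(k/\rho)$, and let $P_{>\rho}=1-P_{\leq\rho}$. For $N\in2^{\mathbb{Z}}$ put $P_{N}=P_{\leq N}-P_{\leq N/2}$.

In $L_{x}^{q}L_{y,t}^{r}(I)$ the inner norm is taken over $(y,t)\in\R^{2}\times I$. Besides $S_{I}$ and $X_{I}$ we use
\[
\|u\|_{Z_{I}}\coloneqq\|u\|_{L_{I}^{\infty}\Hd}+\|u\|_{X_{I}},\qquad\|F\|_{\cN_{I}}\coloneqq\|\nabla F\|_{L_{x}^{1}L_{y,t}^{2}(I)}.
\]
The symmetries that act on $\Hax$ are
\[
(g_{\lambda,x_{0}}\phi)(x,y)\coloneqq\lambda^{1/2}\phi(\lambda(x-x_{0}),\lambda y),\qquad\lambda>0,\ x_{0}\in\R.
\]
The norms of $S$, $X$ and $Z$ are invariant under the corresponding maps of solutions. We let $\cW\coloneqq\{\pm g_{\lambda,x_{0}}W\}$.

\subsection*{Organization of the Paper}

Section \ref{sec:mono} contains the monotonicity formula. Section \ref{sec:WP}, which is independent of it, contains the proof of Theorem \ref{thm:LWP} and the perturbation theory. In Section \ref{sec:critical} we construct a critical element and prove its compactness. In Section \ref{sec:preclusion} we rule it out and prove Theorems \ref{thm:main} and \ref{thm:threshold}.

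\section{Monotonicity Formula}\label{sec:mono}

\subsection{Positivity of the Transverse Virial}

Define the set of \emph{admissible data} and the threshold energy by
\begin{align*}
\cA & \coloneqq\Hax, & E_{*} & \coloneqq\infty & & \text{if }\mu=-1,\\
\cA & \coloneqq\{u\in\Hax:E(u)\leq E(W),\ \|\nabla u\|_{2}\leq\|\nabla W\|_{2}\}, & E_{*} & \coloneqq E(W) & & \text{if }\mu=+1.
\end{align*}
The set $\cA$ is closed and is preserved by each $g_{\lambda,x_{0}}$. We recall the sharp Sobolev inequality \cite{Aub,Tal}:
\begin{equation}
\|u\|_{6}^{6}\leq\|\nabla W\|_{2}^{-4}\|\nabla u\|_{2}^{6},\label{eq:sobolev}
\end{equation}
with equality only for multiples of translates and dilates of $W$. For $\mu=+1$ we have $\|W\|_{6}^{6}=\|\nabla W\|_{2}^{2}=3E_{*}$.

\begin{lem}[Coercivity]\label{lem:coercive}\ 
\begin{enumerate}
\item If $\mu=-1$, or if $\|\nabla u\|_{2}\leq\|\nabla W\|_{2}$, then $\|\nabla u\|_{2}^{2}\leq3E(u)$.
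\item A solution that meets $\cA$ stays in $\cA$.
\item If $u\in\cA\setminus\{0\}$, then $K(u)>0$, unless $\mu=+1$ and $u\in\cW$.
\end{enumerate}
\end{lem}

\begin{proof}
Axial symmetry is preserved by uniqueness, so everything is clear when $\mu=-1$. Let $\mu=+1$. If $\|\nabla u\|_{2}\leq\|\nabla W\|_{2}$, then \eqref{eq:sobolev} gives $\|u\|_{6}^{6}\leq\|\nabla u\|_{2}^{2}$, which is (1). If $u\in\cA$ and $\|\nabla u\|_{2}=\|\nabla W\|_{2}$, then (1) is an equality. Hence so is \eqref{eq:sobolev}, and $u\in\cW$. Elements of $\cW$ are static solutions, so (2) follows from continuity, uniqueness and conservation of energy.

For (3), write $\|\partial_{x}u\|_{2}^{2}=\alpha E_{*}$ and $\|\nabla_{y}u\|_{2}^{2}=2\beta E_{*}$. Then $\alpha,\beta>0$ and $\alpha+2\beta\leq3$. Applying \eqref{eq:sobolev} to $u(\lambda x,y)$ with $\lambda=(\beta/\alpha)^{1/2}$ gives $\|u\|_{6}^{6}\leq3E_{*}\alpha\beta^{2}$. Therefore
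\[
K(u)\geq2E_{*}\beta(1-\alpha\beta),\qquad2E(u)\geq E_{*}\big(\alpha(1-\beta^{2})+2\beta\big).
\]
Suppose that $K(u)\leq0$, so that $\alpha\beta\geq1$. Then $\beta^{-1}+2\beta\leq3$, which forces $\beta\leq1$. Hence
\[
2\geq\frac{2E(u)}{E_{*}}\geq\frac{1-\beta^{2}}{\beta}+2\beta=\beta+\frac{1}{\beta}.
\]
So $\beta=1$ and $\alpha=1$. Thus $\|\nabla u\|_{2}=\|\nabla W\|_{2}$, and $u\in\cW$.
\end{proof}

\subsection{The Truncated Functional}

For $R>0$ let
\[
a_{R}(y)\coloneqq\frac{y}{(1+|y|^{2}/R^{2})^{1/2}},\qquad\Sigma_{R}\coloneqq(1-R^{2}\partial_{x}^{2})^{-1},\qquad I_{R}\coloneqq-R^{2}\partial_{x}\Sigma_{R}.
\]
The operator $\Sigma_{R}$ is convolution in $x$ with $(2R)^{-1}e^{-|x|/R}$. Since $\partial_{x}I_{R}=1-\Sigma_{R}$, the operator $I_{R}$ is a truncation of $\partial_{x}^{-1}$. Define
\[
\cM_{R}(u)\coloneqq\frac{1}{2}\int(I_{R}u)\,a_{R}\cdot\nabla_{y}u.
\]
As $\|I_{R}u\|_{2}\leq R^{2}\|\partial_{x}u\|_{2}$ and $|a_{R}|\leq R$, this is a continuous quadratic form on $\Hd$, and
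\begin{equation}
|\cM_{R}(u)|\leq\tfrac{1}{2}R^{3}\|\nabla u\|_{2}^{2}.\label{eq:upper}
\end{equation}
The next inequality, a relative of the radial lemma of Strauss \cite{Str}, controls the error caused by $\Sigma_{R}$.

\begin{lem}[Weighted Sobolev inequality]\label{lem:weighted}
For $u\in\Hax$ we have
\[
\big\||y|^{1/10}u\big\|_{L_{y}^{10}L_{x}^{5}}\lesssim\|\nabla u\|_{2}.
\]
\end{lem}

\begin{proof}
By density we may take $u\in C_{c}^{\infty}$. With $r=|y|$,
\[
r\int_{\R}u^{4}\,dx\leq4\int_{r}^{\infty}\int_{\R}|u|^{3}|\partial_{r}u|\,dx\,r'dr'\lesssim\|u\|_{6}^{3}\|\nabla u\|_{2}.
\]
By the Cauchy--Schwarz inequality in $x$,
\[
\int_{\R^{2}}|y|\Big(\int_{\R}|u|^{5}dx\Big)^{2}dy\leq\Big(\sup_{y}|y|\int_{\R}u^{4}dx\Big)\|u\|_{6}^{6}\lesssim\|\nabla u\|_{2}^{10}.\qedhere
\]
\end{proof}

The kernel of $\Sigma_{R}$ has $L^{2}$ norm $\frac{1}{2}R^{-1/2}$, and $|a_{R}|\leq\min(|y|,R)$. So Young's inequality in $x$ gives, for any $F$,
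\begin{equation}
\|a_{R}\Sigma_{R}F\|_{2}\leq\big\|\min(1,|y|/R)^{1/2}\,|y|^{1/2}F\big\|_{L_{y}^{2}L_{x}^{1}}.\label{eq:young}
\end{equation}
For $u\in\Hax$ set $v=(1-\Sigma_{R})^{1/2}u$. Note that
\begin{equation}
R^{-2}\|v\|_{2}^{2}=\int\frac{\xi^{2}}{1+R^{2}\xi^{2}}|\hat{u}|^{2}\,dk.\label{eq:vL2}
\end{equation}
Writing $a=a_{R}=(a_{1},a_{2})$ and summing over $i,j\in\{1,2\}$, we define
\begin{equation}
\begin{split}
\cD_{R}(u)\coloneqq & \int(\partial_{y_{i}}a_{j})\,\partial_{y_{i}}v\,\partial_{y_{j}}v-\frac{1}{4}\int(\Delta_{y}\dv a)\,v^{2}-\frac{\mu}{3}\int(\dv a)\,u^{6}\\
 & +\mu\int\Sigma_{R}(u^{5})\,a\cdot\nabla_{y}u+\frac{\mu}{2}\int\Sigma_{R}(u^{5})(\dv a)\,u.
\end{split}\label{eq:DR}
\end{equation}
All five terms are finite, by \eqref{eq:young}, \eqref{eq:vL2} and Lemma \ref{lem:weighted}. A change of variables shows that
\begin{equation}
\cD_{R}(g_{\lambda,x_{0}}\phi)=\cD_{\lambda R}(\phi).\label{eq:Dscaling}
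\end{equation}

\begin{prop}[Truncated virial identity]\label{prop:virial}
If $u$ is an axisymmetric solution on $[t_{1},t_{2}]$, then
\[
\cM_{R}(u(t_{2}))-\cM_{R}(u(t_{1}))=\int_{t_{1}}^{t_{2}}\cD_{R}(u(t))\,dt.
\]
\end{prop}

\begin{proof}
We drop the subscript $R$. The Gagliardo--Nirenberg inequality gives $\|u\|_{10}^{10}\lesssim\|u\|_{6}^{22/3}\|\nabla u\|_{4}^{8/3}$, so
\begin{equation}
u^{5}\in L_{t}^{2}L^{2}\cap C_{t}L^{6/5}\quad\text{on }[t_{1},t_{2}].\label{eq:u5}
\end{equation}
Let $\Pi=P_{\leq N}-P_{\leq1/N}$ and $U=\Pi u$. Then $U\in C_{t}^{1}H^{m}$ for all $m$, and
\begin{equation}
\partial_{t}U=-\partial_{x}(\Delta U+\mu\Pi(u^{5})).\label{eq:reg}
\end{equation}

The operator $A=a\cdot\nabla_{y}+\frac{1}{2}\dv a$ is skew-symmetric and commutes with Fourier multipliers in $x$. The operator $I$ is skew-symmetric and commutes with functions of $y$, so $\langle IU,(\dv a)U\rangle=0$. Hence $\cM(U)=\frac{1}{2}\langle IU,AU\rangle$, and
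\[
\frac{d}{dt}\cM(U)=\langle I\partial_{t}U,AU\rangle=-\langle\Delta\tilde{U},A\tilde{U}\rangle-\mu\langle(1-\Sigma)\Pi(u^{5}),AU\rangle,
\]
where $\tilde{U}=(1-\Sigma)^{1/2}U$. The longitudinal dispersion drops out, because $\langle\partial_{x}^{2}\tilde{U},A\tilde{U}\rangle=-\langle\partial_{x}\tilde{U},A\partial_{x}\tilde{U}\rangle=0$. Integration by parts in $y$ gives
\[
-\langle\Delta_{y}\tilde{U},A\tilde{U}\rangle=\int(\partial_{y_{i}}a_{j})\,\partial_{y_{i}}\tilde{U}\,\partial_{y_{j}}\tilde{U}-\frac{1}{4}\int(\Delta_{y}\dv a)\,\tilde{U}^{2}.
\]

Integrate in time and let $N\to\infty$. The quadratic terms are continuous on $\Hd$, by \eqref{eq:vL2}. In the nonlinear term we pair $L^{2}$ with $L^{2}$ for the part containing $a\cdot\nabla_{y}U$, and $L^{6/5}$ with $L^{6}$ for the rest. By \eqref{eq:u5}, it converges to the time integral of $-\mu\langle(1-\Sigma)u^{5},Au\rangle$. For almost every $t$ we have $u^{6}\in W^{1,1}$, and then
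\[
\langle u^{5},Au\rangle=\Big(-\frac{1}{6}+\frac{1}{2}\Big)\int(\dv a)\,u^{6}.
\]
This yields \eqref{eq:DR}.
\end{proof}

\begin{prop}[Monotonicity on compact sets]\label{prop:mono}
Let $\cK\subset\cA\setminus\{0\}$ be compact in $\Hd$. If $\mu=+1$, assume that $\cK\cap\cW=\emptyset$. Then there are $R_{0},\kappa>0$ such that
\[
\cD_{R}(\phi)\geq\kappa\qquad\text{for all }\phi\in\cK\text{ and }R\geq R_{0}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:coercive}, $K$ has a positive minimum on $\cK$. So it suffices to prove that $\cD_{R}\to K$ uniformly on $\cK$ as $R\to\infty$.

We have $|\nabla_{y}a_{R}|\lesssim1$ and $|\Delta_{y}\dv a_{R}|\lesssim R^{-2}$, and $\Sigma_{R}$ is a contraction on every $L^{q}$. Together with \eqref{eq:vL2}, \eqref{eq:young}, Lemma \ref{lem:weighted} and H\"older's inequality, this shows that $\cD_{R}$ is Lipschitz on bounded subsets of $\Hax$, uniformly in $R$. It is therefore enough to prove convergence for each fixed $u\in\Hax$.

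As $R\to\infty$, we have $v\to u$ in $\Hd$, and $\partial_{y_{i}}a_{j}\to\delta_{ij}$ pointwise and boundedly. So the first and third terms of \eqref{eq:DR} together converge to $K(u)$. The second term tends to zero by \eqref{eq:vL2} and dominated convergence. The fourth tends to zero by \eqref{eq:young} and dominated convergence, since $|y|^{1/2}u^{5}\in L_{y}^{2}L_{x}^{1}$. The fifth tends to zero because $\Sigma_{R}\to0$ strongly on $L^{6/5}$.
\end{proof}

\section{Well-posedness Theory}\label{sec:WP}

No symmetry is assumed in this section.

\subsection{Linear Estimates}

The local smoothing estimate and the $L^{4}$ estimate below are known; see \cite{RV,Gr15}. We include the short proof, since we need other exponents as well.

\begin{lem}\label{lem:strichartz}
We have $\|\nabla V(t)\varphi\|_{L_{x}^{\infty}L_{y,t}^{2}}\lesssim\|\varphi\|_{2}$. If $\hat{\varphi}$ is supported in $\{N/2\leq|k|\leq2N\}$, then
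\[
\|V(t)\varphi\|_{L_{x}^{q}L_{y,t}^{r}}\lesssim_{r}N^{1-\frac{4}{r}}\|\varphi\|_{2},\qquad\frac{1}{q}+\frac{1}{r}=\frac{1}{2},\quad2<r<\infty.
\]
\end{lem}

\begin{proof}
The symbol of $V(t)$ is $e^{it\omega}$ with $\omega=\xi(\xi^{2}+|\eta|^{2})$. For fixed $\eta$, change variables from $\xi$ to $\omega$ and apply Plancherel's theorem in $(y,t)$. For every $x$ this gives
\[
\|V(t)\varphi(x,\cdot)\|_{L_{y,t}^{2}}^{2}=c\int\frac{|\hat{\varphi}|^{2}}{3\xi^{2}+|\eta|^{2}}\,dk,
\]
and the first estimate follows.

For the second we may take $N=1$ by scaling. Let $\psi$ be a smooth real cutoff to $|k|\sim1$ that equals $1$ on the support of $\hat{\varphi}$. Define $T(x):L^{2}(\R^{3})\to L_{y,t}^{2}$ by $T(x)f=(V(t)\psi(D)f)(x,\cdot)$. These operators are uniformly bounded by the first part. Moreover, $T(x)T(x')^{*}$ is convolution in $(t,y)$ with a constant multiple of $\Gamma(t,x-x',y)$, where
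\[
\Gamma(t,x,y)=\int e^{i(x\xi+y\cdot\eta+t\omega)}\psi(k)^{2}\,dk.
\]
The Hessian of $\omega$ has rank at least two when $k\neq0$. Indeed, its $\eta\eta$ block is $2\xi\,\mathrm{Id}$, and at $\xi=0$ its mixed entries are $2\eta$. Stationary phase in two variables \cite[Chapter VIII]{Stein} gives $|\Gamma|\lesssim|t|^{-1}$. When $|x|\gg|t|$, one integration by parts in $\xi$ gives $|\Gamma|\lesssim|x|^{-1}$. Thus $|\Gamma|\lesssim|x|^{-1}$ everywhere. By interpolation,
\[
\|T(x)T(x')^{*}\|_{L_{y,t}^{r'}\to L_{y,t}^{r}}\lesssim|x-x'|^{-(1-\frac{2}{r})}=|x-x'|^{-\frac{2}{q}}.
\]
The Hardy--Littlewood--Sobolev inequality in $x$ and the $TT^{*}$ argument finish the proof.
\end{proof}

To pass to the Duhamel term we use the embedding $V^{2}\subset U^{8/3}$ of \cite{KT} and \cite[Corollary 2.6]{HHK}, in the following form. Let $h$ be a continuous function from an interval to a Hilbert space, such that
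\[
\sup_{t}\|h(t)\|+\sup_{t_{0}<\dots<t_{m}}\Big(\sum_{j}\|h(t_{j})-h(t_{j-1})\|^{2}\Big)^{1/2}\leq A.
\]
Then $h=\sum_{l}c_{l}h_{l}$ with $\sum_{l}|c_{l}|\lesssim A$. Here each $h_{l}=\sum_{j}\mathbf{1}_{I_{j}}\varphi_{j}$ is a step function over disjoint intervals, with $\sum_{j}\|\varphi_{j}\|^{8/3}\leq1$.

\begin{prop}[Linear estimates]\label{prop:linear}
Let $t_{0}\in I$, and let
\[
u(t)=V(t-t_{0})\varphi+\int_{t_{0}}^{t}V(t-s)\partial_{x}F(s)\,ds,\qquad A=\|\varphi\|_{\Hd}+\|F\|_{\cN_{I}}<\infty.
\]
Then $u\in C_{I}\Hd$, and
\begin{align}
\|u\|_{Z_{I}} & \lesssim A,\label{eq:lin}\\
\|\nabla P_{N}u\|_{L_{x}^{8}L_{y,t}^{8/3}(I)} & \lesssim N^{-1/2}A,\label{eq:smoothing}\\
\|u\|_{S_{I}} & \lesssim A^{1/2}\Big(\sup_{N}N^{-1/2}\|P_{N}u\|_{L_{t,x,y}^{\infty}(I)}\Big)^{1/2}.\label{eq:refined}
\end{align}
\end{prop}

\begin{proof}
The dual of the local smoothing estimate gives, for each interval $J\subseteq I$,
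\begin{equation}
\Big\|\int_{J}V(-s)\partial_{x}F(s)\,ds\Big\|_{\Hd}\lesssim\|F\|_{\cN_{J}}.\label{eq:dual}
\end{equation}
For disjoint intervals $J_{j}$, Minkowski's inequality gives $\sum_{j}\|F\|_{\cN_{J_{j}}}^{2}\leq\|F\|_{\cN_{I}}^{2}$. So $h(t)=V(-t)u(t)$ is continuous in $\Hd$ and satisfies the hypothesis above with constant $O(A)$.

Put $G=\sup_{N}N^{1/2}|P_{N}u|$, and consider the three seminorms
\begin{equation}
\|\nabla u\|_{L_{t,x,y}^{4}},\qquad N^{1/2}\|\nabla P_{N}u\|_{L_{x}^{8}L_{y,t}^{8/3}},\qquad\|G\|_{L_{x}^{8/3}L_{y,t}^{8}}.\label{eq:three}
\end{equation}
If $u=V(t)\varphi$, each of them is $O(\|\varphi\|_{\Hd})$ by Lemma \ref{lem:strichartz}. For the first we also use the Littlewood--Paley inequality. For the third we bound the supremum by the $\ell^{2}$ sum and use Minkowski's inequality.

All exponents in \eqref{eq:three} are at least $8/3$. So each of these seminorms satisfies $\|\sum_{j}u_{j}\|^{8/3}\leq\sum_{j}\|u_{j}\|^{8/3}$ whenever the $u_{j}$ have disjoint time supports. It is therefore $O(1)$ on each $V(t)h_{l}(t)$, and hence $O(A)$ on $u$. In particular, \eqref{eq:smoothing} holds.

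Let $b$ denote the supremum in \eqref{eq:refined}. As in \cite{GMO}, we estimate pointwise
\[
|u|\leq\sum_{N}\min\big(N^{1/2}b,N^{-1/2}G\big)\lesssim b^{1/2}G^{1/2}.
\]
Taking the $L_{x}^{16/3}L_{y,t}^{16}$ norm gives \eqref{eq:refined}. Bernstein's inequality gives $b\lesssim A$, and \eqref{eq:lin} follows.
\end{proof}

\subsection{Local Theory and Long-time Perturbation}

By H\"older's inequality,
\begin{equation}
\begin{split}
\|u^{5}\|_{\cN_{I}} & \lesssim\|u\|_{S_{I}}^{4}\|\nabla u\|_{L_{t,x,y}^{4}(I)},\\
\|u^{5}-v^{5}\|_{\cN_{I}} & \lesssim(\|u\|_{X_{I}}+\|v\|_{X_{I}})^{4}\|u-v\|_{X_{I}}.
\end{split}\label{eq:nonlin}
\end{equation}
The norms $\|u\|_{S_{J}}$ and $\|u\|_{X_{J}}$ depend continuously on the endpoints of $J$. For disjoint intervals $I_{j}\subseteq I$, Minkowski's inequality gives
\begin{equation}
\sum_{j}\|u\|_{S_{I_{j}}}^{16}\leq\|u\|_{S_{I}}^{16},\label{eq:superadd}
\end{equation}
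and the same holds for the $L^{4}$ norm of $\nabla u$. Hence an interval on which the $S$ norm (or the $X$ norm) is at most $B$ splits into $O(1+(B/\delta)^{16})$ intervals on which it is at most $\delta$.

\begin{proof}[Proof of Theorem \ref{thm:LWP}]
Suppose that $\|V(t)u_{0}\|_{X_{J}}\leq\delta$, where $\delta$ is a small absolute constant. By \eqref{eq:lin} and \eqref{eq:nonlin}, the Duhamel map is a contraction on the ball of radius $2\delta$ in $X_{J}$. The hypothesis holds for short intervals $J$, and for $J=\R$ when $u_{0}$ is small. This gives existence and the small data statement. Uniqueness follows from \eqref{eq:nonlin} on short intervals.

If $u$ is a solution on a compact interval $J\ni t_{0}$ and $\|u\|_{S_{J}}\leq\delta$, then $\|u\|_{Z_{J}}\lesssim\|u(t_{0})\|_{\Hd}+\delta^{4}\|u\|_{Z_{J}}$. By subdivision, for any interval $I\ni t_{0}$,
\begin{equation}
\|u\|_{S_{I}}\leq B\quad\Longrightarrow\quad\|u\|_{Z_{I}}+\|u^{5}\|_{\cN_{I}}\lesssim_{B}\|u(t_{0})\|_{\Hd}.\label{eq:apriori}
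\end{equation}
If this applies to $I=[0,T_{+})$, then $V(-t)u(t)$ converges as $t\to T_{+}$, by \eqref{eq:dual}. For finite $T_{+}$ we could then extend the solution. So $T_{+}=+\infty$ and $u$ scatters.

It remains to prove conservation of energy on a short interval $J$. Let $P=P_{\leq N}$, and let $u^{N}$ solve the equation with nonlinearity $P((Pu)^{5})$ and the same data. The operators $P$ are uniformly bounded on $X_{J}$ and $\cN_{J}$, and converge strongly to the identity there. So the contraction argument is uniform in $N$, and $u^{N}\to u$ in $Z_{J}$.

The part of $u^{N}$ with frequencies $|k|>2N$ is a free wave, so its $\Hd$ norm is constant. The remaining part $v$ is $C^{1}$ with values in $\Hd$. It solves $\partial_{t}v=-\partial_{x}w$, where $w=\Delta v+\mu P((Pv)^{5})\in H^{1}$. Thus
\[
\frac{d}{dt}\int\frac{1}{2}|\nabla v|^{2}-\frac{\mu}{6}(Pv)^{6}=\langle w,\partial_{x}w\rangle=0.
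\]
So $\int\frac{1}{2}|\nabla u^{N}|^{2}-\frac{\mu}{6}(Pu^{N})^{6}$ is constant, and we let $N\to\infty$.
\end{proof}

\begin{prop}[Long-time perturbation]\label{prop:perturbation}
For every $B>0$ there is $\epsilon_{0}>0$ with the following property. Let $I$ be any interval, and let $\tilde{u}\in C_{I}\Hd$ be a Duhamel solution of
\[
\partial_{t}\tilde{u}+\partial_{x}(\Delta\tilde{u}+\mu\tilde{u}^{5}+e)=0
\]
with $\|\tilde{u}\|_{X_{I}}\leq B$. Suppose that $t_{0}\in I$ and
\[
\epsilon\coloneqq\|u_{0}-\tilde{u}(t_{0})\|_{\Hd}+\|e\|_{\cN_{I}}\leq\epsilon_{0}.
\]
Then the solution of \eqref{eq:ZK} with $u(t_{0})=u_{0}$ exists on $I$, and $\|u-\tilde{u}\|_{Z_{I}}\lesssim_{B}\epsilon$.
\end{prop}

\begin{proof}
Split $I$ into $O_{B}(1)$ intervals on which $\|\tilde{u}\|_{X}\leq\delta$, with $t_{0}$ among the endpoints. On an interval $J$ adjacent to $t_{0}$, the difference $w=u-\tilde{u}$ should be a fixed point of
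\[
w\mapsto V(t-t_{0})(u_{0}-\tilde{u}(t_{0}))-\int_{t_{0}}^{t}V(t-s)\partial_{x}\big(\mu(\tilde{u}+w)^{5}-\mu\tilde{u}^{5}-e\big)\,ds.
\]
By \eqref{eq:lin} and \eqref{eq:nonlin}, this map is a contraction on the ball of radius $\delta$ in $X_{J}$, and the fixed point obeys $\|w\|_{Z_{J}}\leq C\epsilon$. We repeat the argument on the next interval with $(C+1)\epsilon$ in place of $\epsilon$. This is possible $O_{B}(1)$ times if $\epsilon_{0}$ is small.
\end{proof}

\section{Existence of Critical Element}\label{sec:critical}

For $0\leq E<E_{*}$, let $L(E)$ be the supremum of $\|u\|_{S_{I}}$ over all compact intervals $I$ and all solutions $u$ on $I$ with values in $\cA$ and energy at most $E$. Define
\[
E_{c}\coloneqq\sup\{E\in[0,E_{*}):L(E)<\infty\}.
\]
By Lemma \ref{lem:coercive} and the small data theory, $E_{c}>0$. By Theorem \ref{thm:LWP}, admissible data with energy less than $E_{c}$ give global solutions that scatter. So Theorem \ref{thm:main} is the statement that $E_{c}=E_{*}$.

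\subsection{Concentration}

\begin{lem}[Concentration near the axis]\label{lem:concentration}
For every $A>0$ there are $c_{0},C_{0}>0$ with the following property. Let $u$ be an axisymmetric solution on a compact interval $J$, with $\|u\|_{L_{J}^{\infty}\Hd}\leq A$ and $\|u\|_{S_{J}}=1$. Then there are $t_{0}\in J$, $N\in2^{\mathbb{Z}}$ and $x_{0}\in\R$ such that $\phi=g_{N,x_{0}}^{-1}u(t_{0})$ satisfies
\begin{equation}
\sup_{|y|\leq C_{0}}|P_{1}\phi(0,y)|\geq c_{0}.\label{eq:bubble}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:apriori} and \eqref{eq:refined}, there are $c_{0}=c_{0}(A)$ and $t_{0},N,x_{0},y_{0}$ such that $|P_{N}u(t_{0},x_{0},y_{0})|\geq c_{0}N^{1/2}$. After rescaling, $|P_{1}\phi(0,Ny_{0})|\geq c_{0}$.

Since $\|\nabla P_{1}\phi\|_{\infty}\lesssim A$, we have $|P_{1}\phi|\geq c_{0}/2$ on a ball around $(0,Ny_{0})$ whose radius depends only on $A$. The function $P_{1}\phi$ is axisymmetric. Rotating the ball gives $\gtrsim_{A}|Ny_{0}|$ disjoint balls with the same property. As $\|P_{1}\phi\|_{6}\lesssim A$, we conclude that $|Ny_{0}|\lesssim_{A}1$.
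\end{proof}

Weak convergence in $\Hd$ implies locally uniform convergence after applying $P_{1}$. So every weak limit of functions satisfying \eqref{eq:bubble} is nonzero.

\subsection{Decoupling}

\begin{lem}[Weakly vanishing solutions]\label{lem:weak}
Let $w_{n}$ be global solutions that are bounded in $Z_{\R}$, with $w_{n}(0)\rightharpoonup0$ in $\Hd$. Then $w_{n}\to0$ and $\nabla w_{n}\to0$ in $L_{\mathrm{loc}}^{2}(\R\times\R^{3})$.
\end{lem}

\begin{proof}
It suffices to prove this along a subsequence. For fixed $N$, the equation and Bernstein's inequality show that $P_{\leq N}w_{n}$ and $\nabla P_{\leq N}w_{n}$ are uniformly bounded and uniformly Lipschitz in $(t,x,y)$. By the Arzel\`a--Ascoli theorem, we may assume that they converge locally uniformly for every dyadic $N$. Then $w_{n}(t)$ has a weak limit $w(t)$ in $\Hd$ for every $t$.

By \eqref{eq:nonlin} and \eqref{eq:smoothing}, uniformly in $n$,
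\[
\|\nabla P_{>N}w_{n}\|_{L_{x}^{8}L_{y,t}^{8/3}}\lesssim N^{-1/2},\qquad\|P_{>N}w_{n}\|_{L_{t}^{\infty}L^{2}}\lesssim N^{-1}.
\]
Hence $w_{n}\to w$ and $\nabla w_{n}\to\nabla w$ in $L_{\mathrm{loc}}^{2}$, and $w\in Z_{\R}$ by Fatou's lemma.

For each $t$, Rellich's theorem gives $w_{n}(t)^{5}\rightharpoonup w(t)^{5}$ in $L^{6/5}$. We may therefore pass to the limit in the Duhamel formula, tested against a Schwartz function. By Proposition \ref{prop:linear}, $w\in C_{t}\Hd$. So $w$ is a solution with $w(0)=0$, and $w=0$ by uniqueness.
\end{proof}

\begin{lem}[Error estimate]\label{lem:error}
If $v\in X_{\R}$ and $w_{n}$ is as in Lemma \ref{lem:weak}, then
\[
\|(v+w_{n})^{5}-v^{5}-w_{n}^{5}\|_{\cN_{\R}}\to0.
\]
\end{lem}

\begin{proof}
The gradient of this expression is bounded by a constant times
\[
(|v|+|w_{n}|)^{3}\big(|v||\nabla w_{n}|+|w_{n}||\nabla v|\big).
\]
By H\"older's inequality, it suffices to show that $v\nabla w_{n}$ and $w_{n}\nabla v$ tend to zero in $Y=L_{x}^{16/7}L_{y,t}^{16/5}$. We have $\|fh\|_{Y}\leq\|f\|_{S_{\R}}\|h\|_{L_{t,x,y}^{4}}$. So we may approximate $v$ in $S_{\R}$, and $\nabla v$ in $L^{4}$, by bounded functions with compact support in spacetime.

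On a bounded box, $L^{16/5}$ embeds into $Y$. There $w_{n}$ and $\nabla w_{n}$ are bounded in $L^{4}$ and tend to zero in $L^{2}$. Hence they tend to zero in $L^{16/5}$.
\end{proof}

\subsection{Existence and Compactness of the Critical Element}

\begin{prop}[Palais--Smale condition]\label{prop:PS}
Assume that $E_{c}<\infty$. Let $u_{n}$ be solutions on intervals $I_{n}\ni0$, with values in $\cA$, such that $\limsup_{n}E(u_{n})\leq E_{c}$ and
\begin{equation}
\|u_{n}\|_{S_{I_{n}\cap[0,\infty)}}\to\infty,\qquad\|u_{n}\|_{S_{I_{n}\cap(-\infty,0]}}\to\infty.\label{eq:bothsides}
\end{equation}
(These norms may be infinite.) If $u_{n}(0)\rightharpoonup\phi\neq0$ in $\Hd$, then $u_{n}(0)\to\phi$ strongly, and $\phi\in\cA$. The maximal solution $v$ with data $\phi$ has infinite $S$ norm in each time direction.
\end{prop}

\begin{proof}
Let $r_{n}=u_{n}(0)-\phi$, which is axisymmetric. Suppose that $\|\nabla r_{n}\|_{2}\geq c>0$ along a subsequence. Passing to a further subsequence, $r_{n}\to0$ almost everywhere. By weak convergence and the Brezis--Lieb lemma \cite{BL},
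\begin{align*}
\|\nabla u_{n}(0)\|_{2}^{2} & =\|\nabla\phi\|_{2}^{2}+\|\nabla r_{n}\|_{2}^{2}+o(1),\\
E(u_{n}) & =E(\phi)+E(r_{n})+o(1).
\end{align*}
If $\mu=+1$, the first identity shows that $\|\nabla\phi\|_{2}$ and $\|\nabla r_{n}\|_{2}$ are less than $\|\nabla W\|_{2}$ for large $n$. So for either sign, Lemma \ref{lem:coercive}(1) bounds $E(\phi)$ and $E(r_{n})$ below by a positive constant. The second identity then gives $E'<E_{c}$ such that $E(\phi),E(r_{n})\leq E'$ for large $n$. In particular $\phi,r_{n}\in\cA$.

Let $v$ and $w_{n}$ be the solutions with data $\phi$ and $r_{n}$. Since $L(E')<\infty$, they are global, and by \eqref{eq:apriori} they are bounded in $Z_{\R}$. By Lemma \ref{lem:error}, $v+w_{n}$ solves \eqref{eq:ZK} up to an error that tends to zero in $\cN_{\R}$. It agrees with $u_{n}$ at $t=0$. By Proposition \ref{prop:perturbation}, $\|u_{n}\|_{S_{I_{n}}}$ is bounded for large $n$. This contradicts \eqref{eq:bothsides}.

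So $u_{n}(0)\to\phi$, and $\phi\in\cA$ because $\cA$ is closed. Suppose that $v$ had finite $S$ norm in one time direction. Then it would exist on that half-line and have finite $X$ norm there. Proposition \ref{prop:perturbation} with $\tilde{u}=v$ would again contradict \eqref{eq:bothsides}.
\end{proof}

\begin{thm}[Existence of the critical element]\label{thm:critical}
If $E_{c}<E_{*}$, then there is a solution $u$ with values in $\cA$ such that $E(u)\leq E_{c}$ and $\|u\|_{S_{[0,T_{+})}}=\infty$.
\end{thm}

\begin{proof}
Choose solutions $u_{n}$ on compact intervals, with values in $\cA$, with $\limsup_{n}E(u_{n})\leq E_{c}$, and with $S$ norm at least $2n+1$. By continuity and the triangle inequality, the interval of $u_{n}$ contains $2n+1$ consecutive subintervals on each of which the $S$ norm equals $1$.

Apply Lemma \ref{lem:concentration} on the middle one. After a time translation and a symmetry, we may assume that $u_{n}(0)$ satisfies \eqref{eq:bubble}. By \eqref{eq:superadd}, the norms in \eqref{eq:bothsides} are at least $n^{1/16}$. A subsequence of $u_{n}(0)$ has a nonzero weak limit $\phi$. By Proposition \ref{prop:PS}, the solution with data $\phi$ has the required properties.
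\end{proof}

The next proposition also applies when $E_{c}=E_{*}=E(W)$. This will give Theorem \ref{thm:threshold}.

\begin{prop}[Almost periodicity]\label{prop:compact}
Assume that $E_{c}<\infty$. Let $u$ be a solution with values in $\cA$ such that $E(u)\leq E_{c}$ and $\|u\|_{S_{[0,T_{+})}}=\infty$. Divide $[0,T_{+})$ into consecutive compact intervals $J_{1},J_{2},\dots$ with $\|u\|_{S_{J_{j}}}=1$. Then there are $N_{j}>0$, $x_{j}\in\R$ and $c_{1}>0$ such that
\begin{equation}
|J_{j}|\geq c_{1}N_{j}^{-3}\qquad\text{for all }j,\label{eq:length}
\end{equation}
and such that the closure $\cK$ in $\Hd$ of
\[
\{g_{N_{j},x_{j}}^{-1}u(t):j\geq1,\ t\in J_{j}\}
\]
is a compact subset of $\cA\setminus\{0\}$.
\end{prop}

\begin{proof}
Let $t_{j}\in J_{j}$, $N_{j}$ and $x_{j}$ be given by Lemma \ref{lem:concentration}. Set
\[
u_{j}(t)=g_{N_{j},x_{j}}^{-1}u(t_{j}+N_{j}^{-3}t),\qquad\tilde{J}_{j}=N_{j}^{3}(J_{j}-t_{j}).
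\]
Then $0\in\tilde{J}_{j}$ and $\|u_{j}\|_{S_{\tilde{J}_{j}}}=1$. For each fixed $j$, the set $u_{j}(\tilde{J}_{j})$ is a compact subset of $\cA\setminus\{0\}$. So it suffices to consider a sequence $j\to\infty$ and times $s_{j}\in\tilde{J}_{j}$. We show that, along a subsequence, $|\tilde{J}_{j}|$ is bounded below and $u_{j}(s_{j})$ converges to an element of $\cA\setminus\{0\}$.

The forward $S$ norm of $u_{j}$ is infinite, and the backward one is at least $(j-1)^{1/16}$. By \eqref{eq:bubble} and Proposition \ref{prop:PS}, along a subsequence $u_{j}(0)\to\phi\in\cA\setminus\{0\}$. The solution $v$ with data $\phi$ has infinite norm in each direction. Choose a compact interval $I=[-T_{1},T_{2}]$ in its lifespan with $\|v\|_{S_{[-T_{1},0]}}\geq2$ and $\|v\|_{S_{[0,T_{2}]}}\geq2$. By Proposition \ref{prop:perturbation}, $u_{j}\to v$ in $Z_{I}$.

It follows that $\tilde{J}_{j}\subset I$ for large $j$, and that $\|v\|_{S_{\tilde{J}_{j}}}\to1$. Hence $|\tilde{J}_{j}|$ is bounded below. Along a further subsequence $s_{j}\to s\in I$, and then $u_{j}(s_{j})\to v(s)\in\cA\setminus\{0\}$.
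\end{proof}

\section{Preclusion of Minimal Blowup Solutions}\label{sec:preclusion}

\subsection{Frequency Localized Mass}

Our solutions may have infinite mass. For $\rho>0$ we therefore use
\[
m_{\rho}(\phi)\coloneqq\int(1-\chi(k/\rho))|\hat{\phi}(k)|^{2}\,dk.
\]
This is a continuous quadratic form on $\Hd$, and it is nonincreasing in $\rho$. It satisfies
\begin{equation}
m_{\rho}(g_{\lambda,x_{0}}\phi)=\lambda^{-2}m_{\rho/\lambda}(\phi),\qquad\rho^{2}m_{\rho}(\phi)\leq\int\min(\rho^{2},|k|^{2})|\hat{\phi}|^{2}\,dk.\label{eq:mprop}
\end{equation}

\begin{lem}[Almost conservation]\label{lem:mass}
If $u$ is a solution on $[t_{1},t_{2}]$, then
\[
|m_{\rho}(u(t_{2}))-m_{\rho}(u(t_{1}))|\lesssim\rho\,(t_{2}-t_{1})\sup_{t}\|u(t)\|_{6}^{6}.
\]
\end{lem}

\begin{proof}
With $U=\Pi u$ as in \eqref{eq:reg}, we have $\frac{d}{dt}m_{\rho}(U)=2\mu\langle P_{>\rho}\partial_{x}U,\Pi(u^{5})\rangle$. By \eqref{eq:u5} we may integrate in time and remove $\Pi$. For almost every $t$ we have $u^{6}\in W^{1,1}$, so $\langle\partial_{x}u,u^{5}\rangle=0$. Thus
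\[
m_{\rho}(u(t_{2}))-m_{\rho}(u(t_{1}))=-2\mu\int_{t_{1}}^{t_{2}}\langle P_{\leq\rho}\partial_{x}u,u^{5}\rangle\,dt.
\]
Now use H\"older's inequality and $\|P_{\leq\rho}\partial_{x}u\|_{6}\lesssim\rho\|u\|_{6}$.
\end{proof}

\subsection{Rigidity}

\begin{prop}\label{prop:rigidity}
In the situation of Proposition \ref{prop:compact}, we have $\mu=+1$ and $\cK\cap\cW\neq\emptyset$.
\end{prop}

\begin{proof}
Suppose not, and let $R_{0},\kappa$ be given by Proposition \ref{prop:mono}. Fix $n$ and let $J=J_{1}\cup\dots\cup J_{n}$. Rescaling $u$ changes neither $\cK$ nor $c_{1}$, so we may assume that
\[
\min_{j\leq n}N_{j}=N_{j_{0}}=1
\]
for some $j_{0}\leq n$. All constants below depend only on $\cK$, and in particular not on $n$.

\emph{Step 1: the interval $J$ is short.} Let $t\in J_{j}$ with $j\leq n$. Then $u(t)=g_{N_{j},x_{j}}\phi$ for some $\phi\in\cK$. Since $N_{j}\geq1$, \eqref{eq:Dscaling} gives
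\[
\cD_{R_{0}}(u(t))=\cD_{N_{j}R_{0}}(\phi)\geq\kappa.
\]
By Proposition \ref{prop:virial} and \eqref{eq:upper},
\begin{equation}
|J|\leq\kappa^{-1}R_{0}^{3}\max_{\phi\in\cK}\|\nabla\phi\|_{2}^{2}\eqqcolon C_{1}.\label{eq:short}
\end{equation}

\emph{Step 2: the scales $N_{j}$ are bounded.} The set $\cK$ is compact and does not contain $0$. So there are $\rho_{0},c_{2}>0$ such that $m_{\rho}(\phi)\geq2c_{2}$ for all $\phi\in\cK$ and $\rho\leq\rho_{0}$. As $N_{j_{0}}=1$, we have $m_{\rho}(u(t))\geq2c_{2}$ for $t\in J_{j_{0}}$. By \eqref{eq:short} and Lemma \ref{lem:mass}, $m_{\rho}(u(t))$ varies by $O(\rho)$ on $J$. We can therefore fix $\rho\leq\rho_{0}$, depending only on $\cK$, such that
\[
m_{\rho}(u(t))\geq c_{2}\qquad\text{for all }t\in J.
\]
For $t\in J_{j}$ with $j\leq n$, this and \eqref{eq:mprop} give
\[
c_{2}\rho^{2}\leq\sup_{\phi\in\cK}\int\min\big(\rho^{2}N_{j}^{-2},|k|^{2}\big)|\hat{\phi}|^{2}\,dk.
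\]
By compactness of $\cK$, the right side tends to zero as $N_{j}\to\infty$. Hence $N_{j}\leq C_{2}$ for all $j\leq n$.

\emph{Step 3: conclusion.} By \eqref{eq:length} and \eqref{eq:short},
\[
n\,c_{1}C_{2}^{-3}\leq|J|\leq C_{1}.
\]
This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $E_{c}<E_{*}$. Apply Propositions \ref{prop:compact} and \ref{prop:rigidity} to the solution $u$ of Theorem \ref{thm:critical}. We find that $\mu=+1$ and that $\cK$ meets $\cW$. But every element of $\cK$ has energy $E(u)\leq E_{c}<E(W)$, a contradiction.

So $E_{c}=E_{*}$, and $L(E)<\infty$ for all $E<E_{*}$. Global existence and scattering now follow from Lemma \ref{lem:coercive}(2) and Theorem \ref{thm:LWP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
We now know that $E_{c}=E(W)$. The solution $u$ takes values in $\cA$. If it does not scatter forward in time, then $\|u\|_{S_{[0,T_{+})}}=\infty$. By Propositions \ref{prop:compact} and \ref{prop:rigidity}, there are indices $j_{n}$ and times $t_{n}\in J_{j_{n}}$ such that $g_{N_{j_{n}},x_{j_{n}}}^{-1}u(t_{n})$ converges to an element of $\cW$.

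If $j_{n}\to\infty$ along a subsequence, then $t_{n}\to T_{+}$ along it, and the claim follows after one more fixed symmetry. Otherwise $u(t)\in\cW$ for some $t$. Then $u$ is static and the claim is trivial. Negative times are covered by the symmetry $u(t,x,y)\mapsto u(-t,-x,y)$.
\end{proof}

\begin{rem}\label{rem:symmetry}
Axial symmetry is used in Lemma \ref{lem:weighted}, and in Lemma \ref{lem:concentration} to keep the critical element on the axis. Without it, the critical element could follow a path $y(t)$. Centering \eqref{eq:formal} on that path produces an extra term, in which $\dot{y}(t)$ multiplies the transverse momentum $\int u\,\partial_{x}^{-1}\nabla_{y}u$. The energy does not control this momentum, and \eqref{eq:ZK} has no Galilean symmetry that would remove it. We leave the general case open.
\end{rem}

\end{document}
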